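\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\pw}{\mathcal{PW}}
\newcommand{\tw}{\mathcal{TW}}
\newcommand{\sat}{\mathbf{SAT}}
\newcommand{\nl}{\mathbf{NL}}
\newcommand{\sac}{\mathbf{SAC}}
\newcommand{\mnl}{\mathbf{mNL}}
\newcommand{\msac}{\mathbf{mSAC}}
\newcommand{\csp}{\mathrm{CSP}}
\newcommand{\cl}{\mathrm{cl}}

\title{Width-parameterized SAT: Separating Trees from Paths\\ in Monotone and Black-Box Computation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A formula of tree-width $k$ and size $n$ has path-width $O(k\log n)$. Whether a reduction between $\sat$ instances can avoid this logarithmic loss is a scaled form of the question $\nl$ versus $\sac^1$. We prove that the loss is unavoidable in monotone computation, and in black-box computation with negations.

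For every fixed connected graph $G$, the smallest monotone nondeterministic branching program for binary constraint satisfaction on $G$ over a domain of size $W$ has size $W^{\pw(G)+1}$, up to polylogarithmic factors. No restriction is placed on the order or the number of reads. Applied to growing trees, our bound separates monotone $\nl$ from monotone $\sac^1$ by the optimal $N^{\Omega(\log N)}$.

The lower bound survives when each accepting computation may use polynomially many negated inputs, for a small enough polynomial. It follows that for every $k=\omega(\log n)$ there are formulas with oracle constraints, of tree-width $2k-1$, that no black-box reduction of cost $2^{o(k)}$ can bring below path-width $(1-o(1))\,k\log_3 n$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Dynamic programming decides $\sat$ in time exponential in the tree-width or the path-width of the formula. Alekhnovich and Razborov \cite{AR02} pointed out that memory is the obstacle to using such algorithms. This led Chen, Lou, Papakonstantinou and Tang \cite{CLPT11} to study the complexity of bounded-width instances.

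A factor of $\log n$ appears twice in their work. It is what polynomial space costs in the exponent of the running time, and they conjectured that this cost is necessary. It is also the gap between tree-width and path-width. They showed that $\sat$ of logarithmic tree-width is hard for $\sac^1$, whereas $\sat$ of logarithmic path-width is complete for $\nl$ \cite{Pap09}. So trees are harder than paths unless $\nl=\sac^1$. They suggested that the same holds at larger widths, where no standard assumption is available. This second problem is our subject.

~\\
\noindent\textbf{Question.} Can $\sat$ of tree-width $k$ be reduced to $\sat$ of path-width $O(k)$, or even of path-width $o(k\log n)$?\\

An unconditional ``no'' for arbitrary logspace reductions at $k=\log n$ would separate $\nl$ from $\mathbf P$. We answer ``no'' in two settings. The first is monotone computation. The second is computation that may use negation, but treats the constraints of the instance as oracles and makes fewer queries than it would take to tabulate them. In both settings we determine the leading constant. We do not separate $\nl$ from $\sac^1$, and we do not settle the time-space conjecture of \cite{CLPT11}.

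\paragraph{Related work}
At every width, path-width corresponds to nondeterministic machines that are bounded in time and space, and tree-width corresponds to such machines with a free pushdown store \cite{Pap09,ACLPT14}. Pilipczuk and Wrochna \cite{PW18} added tree-depth to this picture.

Monotone analogues of these classes were organized by Grigni and Sipser \cite{GS92}. Karchmer and Wigderson \cite{KW90} separated monotone $\mathbf{NC}^1$ from monotone $\nl$. Potechin \cite{Pot17} separated monotone $\mathbf L$, in the form of switching networks, from monotone $\nl$. Raz and McKenzie \cite{RM99} separated the levels of the monotone $\mathbf{NC}$ hierarchy, which gives superpolynomial bounds for monotone nondeterministic branching programs on functions higher in that hierarchy. Depth bounds cannot distinguish monotone $\nl$ from monotone $\sac^1$, because both classes have depth $O(\log^2N)$ and the smaller one already needs it. We know of no earlier separation of these two classes.

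Trees are known to be harder than paths in models that limit re-reading. Razgon \cite{Rzg16} proved an $n^{\Omega(k)}$ bound for read-once nondeterministic branching programs on formulas of tree-width $k$. Monotone \emph{arithmetic} circuits and branching programs were separated by Hrube\v{s} and Yehudayoff \cite{HY16}. Komarath, Pandey and Rahul \cite{KPR23} characterized both of these arithmetic models by tree-width and path-width. A monotone arithmetic program can never read a constraint twice, while a Boolean program can. Dalmau \cite{Dal05} related path-width to linear Datalog, where programs must respect the symmetries of the input. Pebbling bounds for tree evaluation are known for thrifty branching programs \cite{CMWBS12}. The algorithm of Cook and Mertz \cite{CM24} shows that such restrictions can matter a great deal.

Chen et al.\ also argued from the Exponential Time Hypothesis that the width of a formula cannot be compressed. Recent preprints report that this hypothesis is false \cite{OAI26,Ant26}. We use neither the hypothesis nor its refutation.

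\paragraph{Our contribution and techniques}
Consider binary constraint satisfaction on a graph $G$ with domain size $W$. Dynamic programming along a path decomposition gives a monotone nondeterministic branching program of size about $W^{\pw(G)+1}$. We show that this exponent is optimal for every connected $G$ (Theorem~\ref{thm:monotone}). For trees of logarithmic height this gives $\mnl\neq\msac^1$ (Corollary~\ref{cor:separation}). We then allow negations (Theorem~\ref{thm:negations}) and derive a tight lower bound for black-box reductions between bounded-width formulas (Theorem~\ref{thm:reduction}).

The same proof gives the exponent $\tw(G)+1$ for monotone circuits. Bounds of the form $W^{\Omega(\tw(G))}$ are within reach of known lifting methods \cite{GGKS20}. We include the circuit case because it costs one paragraph and yields the incompressibility of tree-width.

The proof uses sunflower plucking in the style of Razborov \cite{Raz85} and Alon and Boppana \cite{AB87}. The negative inputs are lifted Tseitin systems \cite{Tse68}, as in \cite{GP18}. The link between Tseitin systems and cops-and-robber games is also known \cite{GTT20}. Our addition is to attach to every partial assignment the \emph{set} of places where the violated parity constraint may be, and to pluck only sunflowers whose petals carry the same set. An accepting path then becomes a search for an invisible robber, however often it re-reads the input. The number of searchers needed for that task is the path-width plus one.

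\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are binary, and $[W]=\{1,\dots,W\}$ with $W\ge2$. Throughout, $G=(V,E)$ is a connected simple graph with $n\ge2$ vertices and maximum degree $\Delta$. The set of edges at $v$ is $E(v)$. A \emph{partial assignment} is a map $\alpha:C\to[W]$ with $C\subseteq V$.

\subsection{Tree-width and graph searching}
A \emph{tree decomposition} of $G$ is a tree whose nodes carry sets of vertices, called bags. Every edge must lie inside some bag, and the bags containing any given vertex must form a nonempty subtree. The width is the largest bag size minus one. The least possible width is $\tw(G)$, and it is $\pw(G)$ when the tree is required to be a path. The complete ternary tree of height $h$ has path-width $h$ \cite{EST94}.

Fix $C\subseteq V$. Two edges are \emph{$C$-adjacent} if they share an endpoint outside $C$. For $R\subseteq E$, let $\cl_C(R)$ be the smallest superset of $R$ that is closed under $C$-adjacency. Call $R$ \emph{$C$-closed} if $\cl_C(R)=R$.

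If $C_0\subseteq C$, then every $C_0$-closed set is $C$-closed, and $\cl_{C_0}(\cl_C(R))=\cl_{C_0}(R)$. If $C\ne\emptyset$, then by connectivity every class of the equivalence relation generated by $C$-adjacency contains an edge incident with $C$. Hence there are at most $\max(2,2^{\Delta|C|})$ sets that are $C$-closed.

We need two classical facts. The first says that $\pw(G)$ searchers cannot clear $G$ in the node search game, even if recontamination is allowed. In its statement, $B_i$ is the set of occupied vertices in round $i$, the searchers outside $C_i$ then leave, and $R_i$ contains the edges where the robber may still be.

\begin{fact}[\cite{KP86,Kin92}]\label{fact:search}
Let $C_0=\emptyset$ and $R_0=E$. For $i=1,\dots,m$, let $B_i\supseteq C_{i-1}\cup C_i$ be sets of vertices, let $F_i$ be a set of edges with both endpoints in $B_i$, and put $R_i=\cl_{C_i}(R_{i-1}\setminus F_i)$. If $|B_i|\le\pw(G)$ for all $i$, then $R_m\neq\emptyset$.
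\end{fact}

\begin{fact}[havens \cite{ST93}]\label{fact:haven}
One can choose, for every $C\subseteq V$ with $|C|\le\tw(G)$, a connected component $H(C)$ of $G-C$, so that $C\subseteq C'$ implies $H(C')\subseteq H(C)$.
\end{fact}

\subsection{Programs and constraint satisfaction}
One definition covers both branching programs and circuits.

\begin{definition}
A \emph{program} consists of a set of gates, an output gate, and a list of rules. Each rule has a \emph{head}, which is a gate, and a \emph{body} of at most two \emph{items}, each a gate or an input literal.

A \emph{proof} of a gate $z$ on input $x$ is a finite tree. It consists of a rule with head $z$ whose literals are true on $x$, together with proofs of the gates in the body of that rule. The program \emph{accepts} $x$ if the output gate has a proof.

The \emph{size} is the number of rules. The program is \emph{monotone} if it has no negated literal. It is \emph{linear} if every body contains at most one gate.
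\end{definition}

A nondeterministic branching program (a switching-and-rectifier network) is a linear program. An arc from $z$ to $z'$ with label $\lambda$ is the rule $z'\leftarrow z,\lambda$, and the source is the head of a rule with empty body. Cycles are allowed. A circuit with binary AND gates, arbitrary OR gates and negations at the inputs is a program with at most one rule per wire.

The class $\mnl$ consists of the function families with monotone linear programs of polynomial size. The class $\msac^1$ consists of the families with monotone circuits of this kind that have polynomial size and logarithmic depth. Repeated squaring gives $\mnl\subseteq\msac^1$.

The function $\csp_{G,W}$ has one input bit $x_{ua,vb}$ for each edge $uv\in E$ and each pair $a,b\in[W]$. The bit says whether $u=a$, $v=b$ is allowed. The function equals $1$ if some $\sigma:V\to[W]$ is allowed on every edge. Let $x^\sigma$ be the input that allows only the $|E|$ pairs used by $\sigma$. A program is \emph{sound} if it accepts only inputs on which $\csp_{G,W}=1$.

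\begin{lemma}\label{lem:dp}
$\csp_{G,W}$ has a monotone program of size $O(n^2W^{\tw(G)+1})$ and a monotone linear program of size $O(n^2W^{\pw(G)+1})$.
\end{lemma}

\begin{proof}
Put an optimal decomposition in nice form \cite{Klo94}, with $O(n^2)$ nodes and with empty bags at the root and the leaves. Each internal node introduces a vertex, forgets a vertex, joins two children with the same bag, or checks one edge inside its bag. Each edge is checked once.

Take a gate $(y,\tau)$ for each node $y$ and each assignment $\tau$ to its bag. A leaf has a rule with empty body. An introduce or forget node has a rule $(y,\tau)\leftarrow(y',\tau')$ for each compatible pair $\tau,\tau'$, where $y'$ is its child. A join node has the rules $(y,\tau)\leftarrow(y',\tau),(y'',\tau)$. A node that checks $uv$ has the rules $(y,\tau)\leftarrow(y',\tau),x_{u\tau(u),v\tau(v)}$. The output is the gate of the root. A path decomposition needs no join nodes.
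\end{proof}

\paragraph{The difficulty with re-reading}
Suppose the accepting paths of $x^\sigma$ and $x^{\sigma'}$ meet at a gate. For a read-once program, one follows the first path to that gate and the second path afterwards. Soundness then forces $\sigma$ and $\sigma'$ to agree on a separator.

For a general program this argument gives nothing. The first part may already have read every pair used by $\sigma$, so the glued input has a solution anyway. We must therefore switch between assignments many times, and make all the pieces run on one unsatisfiable input. The next section does this.

\section{Basic tools}\label{sec:tools}
Fix a sound monotone program $\Pi$ of size $M$. Put $\ell=\pw(G)+1$ if $\Pi$ is linear, and $\ell=\tw(G)+1$ otherwise. In both cases $2\le\ell\le n$. Set
\[
Q=2^{\Delta\ell},\qquad p=\lceil 5\ell Q\log W\rceil .
\]

\subsection{Unsatisfiable inputs}
Fix a vertex $v_0$. A \emph{label} for a vertex $v$ is a vector in $\mathbb F_2^{E(v)}$ whose coordinates sum to $1$ if $v=v_0$, and to $0$ otherwise. Each vertex has between $1$ and $2^\Delta$ labels.

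A \emph{coloring} $\gamma$ gives a label $\gamma(v,a)$ for $v$ to each pair $(v,a)\in V\times[W]$. It defines an input $y^\gamma$, in which $x_{ua,vb}=1$ exactly when $\gamma(u,a)$ and $\gamma(v,b)$ agree in the coordinate $uv$.

Always $\csp_{G,W}(y^\gamma)=0$. A solution would select one label per vertex, with agreement on every edge. The sum of all coordinates of these labels would be $0$ when computed edge by edge, and $1$ when computed vertex by vertex.

For an edge $e$, an \emph{$e$-labeling} is a choice $\beta$ of one label per vertex such that the two endpoints disagree on $e$ and on no other edge.

\begin{lemma}\label{lem:move}
Every edge $e$ has an $e$-labeling. If $e'\in\cl_C(R)$ and $\beta'$ is an $e'$-labeling, then for some $e\in R$ there is an $e$-labeling that equals $\beta'$ on $C$.
\end{lemma}

\begin{proof}
Let $u$ be an endpoint of $e$. Take a path from $v_0$ to $u$, and give each vertex the indicator vector of its edges on this path. Then flip the coordinate $e$ at $u$. All parities are now correct, and the only disagreement is on $e$.

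Next, suppose two distinct edges $f,f'$ share an endpoint $w\notin C$. Flipping the coordinates $f$ and $f'$ at $w$ turns an $f'$-labeling into an $f$-labeling and changes no other vertex. Repeat this along a sequence of $C$-adjacent edges from $e'$ to $R$.
\end{proof}

\subsection{Records}
A \emph{record} is a pair $(\alpha,R)$, where $\alpha:C\to[W]$ is a partial assignment and $R\subseteq E$ is $C$-closed. We assign records to the items of $\Pi$. The variable $x_{ua,vb}$ has the single record
\[
\big(\{u\mapsto a,\ v\mapsto b\},\ E\setminus\{uv\}\big).
\]
The records of gates are those generated by the following two operations.

\begin{description}
\item[Join.] Take a rule with head $z$ and a record $(\alpha_j,R_j)$ of each item in its body. Suppose the $\alpha_j$ are compatible and their domains together contain fewer than $\ell$ vertices. Then $(\bigcup_j\alpha_j,\ \bigcap_jR_j)$ is a record of $z$. For an empty body this record is $(\emptyset,E)$.

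\item[Pluck.] Suppose $(\alpha_1,R),\dots,(\alpha_p,R)$ are records of a gate $z$ with a common domain $C$, and let $C_0\subsetneq C$. Suppose the $\alpha_i$ agree on $C_0$ and take $p$ distinct values at each vertex of $C\setminus C_0$. Then $(\alpha_1|_{C_0},\ \cl_{C_0}(R))$ is a record of $z$.
\end{description}

Both operations produce records, and every record of a gate has a domain of size less than $\ell$. A record of a gate is \emph{reduced} if it is not one of the $p$ premises of any possible application of Pluck at that gate. The record of a variable also counts as reduced.

\begin{lemma}\label{lem:few}
Every item has at most $L=Q\,(n\ell p)^\ell$ reduced records.
\end{lemma}

\begin{proof}
This is clear for a variable. For a gate, there are at most $n^\ell$ choices of the domain $C$, and then at most $Q$ choices of $R$. Fix both, and regard each $\alpha$ as a set of $|C|$ pairs $(v,\alpha(v))$.

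By the Erd\H{o}s--Rado lemma \cite{ER60}, more than $c!\,(p-1)^c$ distinct sets of size $c$ include $p$ sets whose pairwise intersections are all equal. Such $p$ sets are the premises of a Pluck. So at most $|C|!\,(p-1)^{|C|}\le(\ell p)^\ell$ records with this $C$ and $R$ are reduced.
\end{proof}

\subsection{The meaning of a record}
Say that a coloring $\gamma$ \emph{matches} $\beta$ on $\alpha$ if $\gamma(v,\alpha(v))=\beta(v)$ for every $v$ in the domain of $\alpha$.

\begin{definition}
A record $(\alpha,R)$ of an item is \emph{valid} for $\gamma$ if the following holds. Whenever $e\in R$ and $\beta$ is an $e$-labeling that $\gamma$ matches on $\alpha$, the item is true on $y^\gamma$. A gate counts as true if it has a proof.
\end{definition}

\begin{lemma}\label{lem:output}
Suppose $M\le W^\ell$ and $W\ge nQ$. Then every record $(\alpha,R)$ of the output gate has $R=\emptyset$.
\end{lemma}

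\begin{proof}
List all pairs (gate, record of that gate) so that each follows from earlier pairs and from records of variables by one operation. Fix such an operation for each pair. Only heads of rules have records, so the length of the list is at most
\[
M\,(nW+1)^\ell\,Q\le W^{3\ell}Q .
\]

Choose all the labels $\gamma(v,a)$ uniformly and independently. Say that a Pluck in the list \emph{fails} if there is a choice of labels $\mu(v)$, for $v\in C\setminus C_0$, such that no index $i$ satisfies
\[
\gamma(v,\alpha_i(v))=\mu(v)\quad\text{for all }v\in C\setminus C_0 .
\]
For a fixed $\mu$, these $p$ events concern disjoint sets of pairs $(v,a)$, so they are independent. Each has probability at least $1/Q$. There are at most $Q$ choices of $\mu$. The Pluck therefore fails with probability at most $Qe^{-p/Q}\le QW^{-5\ell}$. The probability that some Pluck in the list fails is at most $Q^2W^{-2\ell}<1/Q$, because $W\ge Q$ and $\ell\ge2$.

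We claim that if no Pluck fails, then all records are valid for $\gamma$. The record of $x_{ua,vb}$ is valid because an $e$-labeling with $e\ne uv$ agrees on the edge $uv$. For gates we use induction along the list.

Consider a Join. If $e\in\bigcap_jR_j$ and $\gamma$ matches an $e$-labeling on $\bigcup_j\alpha_j$, then every item of the body is true. Hence the head is true.

Consider a Pluck. Let $e'\in\cl_{C_0}(R)$, and let $\beta'$ be an $e'$-labeling that $\gamma$ matches on $\alpha_1|_{C_0}$. Lemma~\ref{lem:move} gives an edge $e\in R$ and an $e$-labeling $\beta$ that equals $\beta'$ on $C_0$. The Pluck does not fail, so for some $i$ the coloring matches $\beta$ on $\alpha_i|_{C\setminus C_0}$. It also matches $\beta$ on $\alpha_i|_{C_0}=\alpha_1|_{C_0}$. The premise $(\alpha_i,R)$ is valid, so the gate is true. This proves the claim.

Now suppose the output gate has a record $(\alpha,R)$ with some $e\in R$. Fix an $e$-labeling $\beta$. The random coloring matches $\beta$ on $\alpha$ with probability at least $1/Q$. So some $\gamma$ does this while no Pluck fails. Then $\Pi$ accepts $y^\gamma$, which contradicts soundness.
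\end{proof}

\section{Lower bounds for programs}\label{sec:lower}
We keep the convention that $\ell=\pw(G)+1$ for a linear program and $\ell=\tw(G)+1$ otherwise. The loss in our bounds is
\[
K=\big(n\,2^{\Delta\ell}\log W\big)^{12}.
\]

\begin{theorem}\label{thm:monotone}
Let $\Pi$ be a sound monotone program for $\csp_{G,W}$ that accepts $x^\sigma$ for at least a fraction $\delta>0$ of the assignments $\sigma$. Then $\Pi$ has size at least $\delta\,(W/K)^\ell$.
\end{theorem}

\subsection{From accepting computations to searches}
A \emph{certificate} consists of a rule and a reduced record of each item in its body, such that the domains of these records together contain at least $\ell$ vertices. An assignment $\sigma$ \emph{extends} the certificate if it extends each of the partial assignments in it.

\begin{lemma}\label{lem:certificate}
Suppose $M\le W^\ell$ and $W\ge nQ$. If $\Pi$ accepts $x^\sigma$, then $\sigma$ extends some certificate.
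\end{lemma}

\begin{proof}
Suppose not, and fix a proof of the output gate on $x^\sigma$. Working up from the leaves, we give each node of this proof a reduced record of its head, of the form $(\sigma|_C,R)$.

Consider a node. The gates in its body already have such records. The variables in its body are true on $x^\sigma$, so their records also agree with $\sigma$. Let $B$ be the union of the domains, and let $R_j$ be the edge sets of these records. Since $\sigma$ extends no certificate, $|B|<\ell$. Thus Join gives the head the record $(\sigma|_B,\bigcap_jR_j)$.

As long as the current record is not reduced, it is a premise of some Pluck, and we replace it by the conclusion of that Pluck. The domain shrinks each time, so this stops. We end with a reduced record
\begin{equation}\label{eq:step}
\Big(\sigma|_C,\ \cl_C\big(\textstyle\bigcap_jR_j\big)\Big),\qquad C\subseteq B .
\end{equation}
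We show that the record at the root has a nonempty edge set, contrary to Lemma~\ref{lem:output}.

\emph{Linear programs.} The proof is a chain of rules, and the first has no gate in its body. Let $B_i$ be the set $B$ of the $i$-th rule, and let $(\sigma|_{C_i},R_i)$ be the resulting record. Let $F_i$ be the set of edges of $G$ that belong to the variables in that rule. Put $C_0=\emptyset$ and $R_0=E$. Then $B_i\supseteq C_{i-1}\cup C_i$, the edges of $F_i$ lie inside $B_i$, and (\ref{eq:step}) reads
\[
R_i=\cl_{C_i}(R_{i-1}\setminus F_i).
\]
Also $|B_i|\le\ell-1=\pw(G)$. By Fact~\ref{fact:search}, the last $R_i$ is nonempty.

\emph{General programs.} Here $|B|\le\tw(G)$ at every node. Take $H$ from Fact~\ref{fact:haven}, and let $D(C)$ be the set of edges with an endpoint in $H(C)$. This set is nonempty, and any two of its edges are linked by a sequence of $C$-adjacent edges.

We show by induction that the record $(\sigma|_C,R)$ of every node satisfies $R\supseteq D(C)$. For a gate in the body with domain $C_j\subseteq B$, we have $R_j\supseteq D(C_j)\supseteq D(B)$. For a variable in the body, its edge lies inside $B$ and so is not in $D(B)$. Therefore $\bigcap_jR_j\supseteq D(B)$. Since $\emptyset\ne D(B)\subseteq D(C)$, the closure in (\ref{eq:step}) contains all of $D(C)$.
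\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
A program that accepts some input has size $M\ge1$. The bound is therefore trivial if $W<nQ$, since then $W<K$. It is also trivial if $M>W^\ell$.

Otherwise, by Lemma~\ref{lem:few} there are at most $ML^2$ certificates. Each is extended by at most a fraction $W^{-\ell}$ of the assignments. Lemma~\ref{lem:certificate} gives
\[
\delta\le ML^2W^{-\ell}.
\]
We have $L=(2^\Delta n\ell p)^\ell$. Using $p\le6\ell Q\log W$, $\ell\le n$ and $6\le n^3$, we get
\[
2^\Delta n\ell p\le n^6Q^2\log W\le K^{1/2}.
\]
Hence $L^2\le K^\ell$, and the theorem follows.
\end{proof}

\subsection{Programs with negations}
We now drop monotonicity. The program may contain any number of negated literals. We bound only how many of them occur in a single accepting computation.

\begin{theorem}\label{thm:negations}
Let $\Pi$ be a sound program for $\csp_{G,W}$, and let $T\ge1$. Suppose that for at least a fraction $\delta>0$ of the assignments $\sigma$, the input $x^\sigma$ has an accepting proof with at most $T$ distinct negated literals. Then $\Pi$ has size at least
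\[
\frac\delta2\Big(\frac{W}{4TK}\Big)^{\ell}.
\]
\end{theorem}

\begin{proof}
We may assume $W>4TK$. Put $w=\lfloor W/2T\rfloor$, so that $w\ge W/4T\ge2$. Call $\sigma$ \emph{good} if it has a proof as in the statement, and fix one such proof for each good $\sigma$.

Choose independent uniformly random sets $A_v\subseteq[W]$ of size $w$, and then choose $\sigma$ uniformly from $\prod_vA_v$. Then $\sigma$ is uniform in $[W]^V$. Given $\sigma$, each set $A_v\setminus\{\sigma(v)\}$ is a uniformly random $(w-1)$-subset of $[W]\setminus\{\sigma(v)\}$.

Call $x_{ua,vb}$ \emph{inside} if $a\in A_u$ and $b\in A_v$, and \emph{outside} otherwise. Condition on a good $\sigma$. A variable that is negated in its proof equals $0$ on $x^\sigma$, so $a\ne\sigma(u)$ or $b\ne\sigma(v)$. Such a variable is inside with probability at most $(w-1)/(W-1)\le1/2T$. With probability at least $1/2$, none of them is inside. So we can fix the sets $A_v$ in such a way that at least a fraction $\delta/2$ of the $\sigma\in\prod_vA_v$ have proofs that negate only outside variables.

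Delete every rule that contains a positive outside literal or a negated inside literal. Erase the negated outside literals from the remaining rules. The result $\Pi'$ is a monotone program on the inside variables. It is no larger than $\Pi$, and it is linear if $\Pi$ is. It accepts $x^\sigma$ for all the assignments just described.

If $\Pi'$ accepts an input, then $\Pi$ accepts the same input with all outside variables set to $0$. That input has a solution. The solution lies in $\prod_vA_v$, because every vertex is incident with an edge. Thus $\Pi'$ is sound for $\csp_{G,w}$. Apply Theorem~\ref{thm:monotone} to $\Pi'$ with the same $\ell$, noting that $K$ does not increase when $W$ is replaced by $w$.
\end{proof}

\subsection{Optimality and the monotone separation}
For a fixed graph, $K$ is polylogarithmic in $W$. So Lemma~\ref{lem:dp} and Theorem~\ref{thm:monotone} match.

\begin{corollary}
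Fix a connected graph $G$ with at least one edge. Up to factors polylogarithmic in $W$, the least size of a monotone nondeterministic branching program for $\csp_{G,W}$ is $W^{\pw(G)+1}$, and the least size of a monotone program is $W^{\tw(G)+1}$.
\end{corollary}

Letting the graph grow separates the two classes.

\begin{corollary}\label{cor:separation}
There is an explicit family of $N$-variable functions in $\msac^1$ whose monotone nondeterministic branching programs have size $N^{\Omega(\log N)}$. In particular, $\mnl\ne\msac^1$.

The same bound holds for nonmonotone programs in which every accepted input has an accepting path with at most $N^{1/9}$ negated literals.
\end{corollary}

\begin{proof}
Let $G$ be the complete ternary tree of height $h\ge5$. Then $\ell=h+1$, $\Delta=4$ and $n\le3^\ell$. Put $W=2^{200\ell}$. The number of variables is $N=(n-1)W^2\le2^{402\ell}$.

For a leaf $v$ let $g_{v,a}=1$. For any other vertex $v$ let
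\[
g_{v,a}=\bigwedge_{u\text{ a child of }v}\ \bigvee_{b\in[W]}\big(x_{va,ub}\wedge g_{u,b}\big).
\]
Then $\csp_{G,W}=\bigvee_ag_{\mathrm{root},a}$. This is a monotone circuit of size $O(N)$ and depth $O(\log N)$ with AND gates of bounded fan-in.

We have $n2^{\Delta\ell}\le2^{6\ell}$ and $\log W\le2^{2\ell}$, so $K\le2^{96\ell}$. For $T=N^{1/9}$ we have $4T\le2^{50\ell}$. Theorem~\ref{thm:negations} with $\delta=1$ gives size at least $2^{50\ell^2-1}=N^{\Omega(\log N)}$.
\end{proof}

The bound is optimal up to the constant in the exponent. Any $\msac^1$ circuit unfolds into a monotone formula of size $N^{O(\log N)}$, and a formula is a series-parallel branching program.

\section{Consequences for bounded-width $\sat$}\label{sec:sat}

\paragraph{Formulas with oracle constraints}
Let $W=2^k$, and regard the input $x$ of $\csp_{G,W}$ as an oracle. Each bit of $x$ has a binary name, consisting of an edge and two $k$-bit values.

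An \emph{oracle constraint} has the form $z\leftrightarrow x[\bar q]$, where $z$ and the entries of the tuple $\bar q$ are Boolean variables or constants. A tuple that names no bit has value $0$. An \emph{oracle formula} $\psi$ is a conjunction of clauses and oracle constraints. Its size $|\psi|$ is the number of its variables, clauses and constraints. Its widths are those of its primal graph, in which two variables are adjacent if they occur in a common clause or constraint. This is the analogue of charging a query tape to the space bound.

The formula $\phi_{G,k}$ has a $k$-tuple of variables $\bar v$ for each vertex $v$, and the constraint $1\leftrightarrow x[uv,\bar u,\bar v]$ for each edge $uv$. It is satisfiable exactly when $\csp_{G,W}(x)=1$. Its tree-width is at most $(\tw(G)+1)k-1$, and its path-width is at most $(\pw(G)+1)k-1$.

\begin{definition}
A \emph{black-box reduction of cost $T$} for $\phi_{G,k}$ is a decision tree of depth at most $T$ that queries bits of $x$. Each leaf carries an oracle formula of size at most $T$. For every $x$, the formula at the leaf reached by $x$ must be satisfiable under $x$ if and only if $\phi_{G,k}$ is.
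\end{definition}

Every reduction that runs in time $T$ and works for every oracle is of this form. We also allow nonuniformity and unlimited computation between queries. The output may introduce new variables, and may consult the oracle positively or negatively at arguments computed from them.

\subsection{Width cannot be compressed}

\begin{theorem}\label{thm:reduction}
Suppose every output of a black-box reduction of cost $T\ge1$ for $\phi_{G,k}$ has path-width at most $r$, and put $\ell=\pw(G)+1$. Then
\[
r\ \ge\ \ell\,\big(k-\log(8TK)\big)-2\log T-O(1).
\]
The same holds for tree-width, with $\ell=\tw(G)+1$. In particular, if $k=\omega(\log n+\Delta\ell)$ and $T=2^{o(k)}$, then $r\ge(1-o(1))\,\ell k$.
\end{theorem}

\begin{proof}
We may assume $T\le W$, since otherwise the right side is negative. Follow the branch of the decision tree on which every answer is $0$, and let $\psi$ be the formula at its leaf. A fixed bit equals $1$ in $x^\sigma$ for a fraction $W^{-2}$ of the assignments. So at least a fraction $1-T/W^2\ge1/2$ of the inputs $x^\sigma$ reach this leaf.

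Apply the construction of Lemma~\ref{lem:dp} to a decomposition of $\psi$ of width $r$, with Boolean assignments to the bags. The variables of a clause or constraint form a clique, so they lie in a common bag, and we check it at one node with that bag. Under an assignment to the bag, it becomes true, false, or a single literal of $x$. Accordingly we keep the rule, omit the rule, or put that literal in its body.

The resulting program accepts $x$ exactly when $\psi$ is satisfiable under $x$. It has $O(T^22^r)$ rules, and it is linear if the decomposition is a path. Each of its proofs contains at most $T$ literals.

Append to the output gate a chain of at most $T$ rules, which check that the bits queried on the chosen branch are $0$. Every input accepted by the new program reaches the chosen leaf and makes $\psi$ satisfiable. So the new program is sound. It accepts at least half of the inputs $x^\sigma$, each with at most $2T$ negated literals. Theorem~\ref{thm:negations} gives
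\[
O(T^22^r)\ \ge\ \frac14\Big(\frac{2^k}{8TK}\Big)^\ell .
\]
Take logarithms. For the last statement, use $\log K=12(\log n+\Delta\ell+\log k)$.
\end{proof}

For these formulas, then, no black-box reduction of cost $2^{o(k)}$ improves the given decomposition by even a constant factor. This is an unconditional black-box form of the incompressibility of width discussed in \cite{CLPT11}.

\begin{remark}
In \cite{CLPT11} width is measured on the incidence graph. The path-width statement still holds if ordinary clauses are attached in that way, and only the oracle constraints form cliques. For each clause in the bag, keep one bit that says whether the clause has been satisfied so far. Update the bit once per literal, and require it to be $1$ when the clause is forgotten. The program still has $O(T^22^r)$ rules.
\end{remark}

\subsection{Trees are harder than paths}

\begin{corollary}\label{cor:trees}
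Let $G$ be the complete ternary tree on $n$ vertices, and let $k=\omega(\log n)$. Then $\phi_{G,k}$ has tree-width at most $2k-1$, and the following hold.
\begin{enumerate}
\item Every black-box reduction of cost $2^{o(k)}$ has an output of path-width at least $(1-o(1))\,k\log_3n$.
\item Every nondeterministic oracle machine that decides $\phi_{G,k}$ for all $x$ in time $2^{o(k)}$ uses space $\Omega(k\log n)$, counting the query tape.
\item With an auxiliary pushdown store, space $O(k)$ and time polynomial in $nk$ suffice.
\end{enumerate}
\end{corollary}

\begin{proof}
Here $\Delta\le4$ and $\ell=\log_3(2n+1)$. So $\log n+\Delta\ell=o(k)$, and the first statement is an instance of Theorem~\ref{thm:reduction}.

For the second, take the configurations of the machine as gates and its transitions as rules. A transition that receives an oracle answer has the corresponding literal in its body. In space $S$ this gives a sound linear program of size $2^{O(S+\log n+\log k)}$. Each accepting computation has $2^{o(k)}$ literals. Now apply Theorem~\ref{thm:negations}.

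For the third, traverse the tree depth first. Guess the value of each vertex on first reaching it, query the edge to its parent, and keep the values of the ancestors on the pushdown store.
\end{proof}

When $k\le n^{O(1)}$ we have $\log n=\Theta(\log|\phi_{G,k}|)$. So Corollary~\ref{cor:trees} covers the whole range of tree-widths from $\omega(\log|\phi|)$ to $|\phi|^{1-\epsilon}$ considered in \cite{CLPT11}.

\section{Conclusions}\label{sec:conclusion}
Path-width determines the exact exponent of monotone nondeterministic branching programs for binary constraint satisfaction. This separates monotone $\nl$ from monotone $\sac^1$. It also shows that black-box reductions from tree-width to path-width must lose the full logarithmic factor.

Theorem~\ref{thm:negations} says nothing once a computation may read about $W$ negated literals, which is enough to scan a row of a constraint table. Removing the bound on negations from Corollary~\ref{cor:separation} would show $\sac^1\not\subseteq\nl/\mathrm{poly}$. An intermediate goal is to allow $W^{2-\epsilon}$ negated literals. This would probably require positive inputs much denser than the $x^\sigma$.

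Our argument relies on the fact that a single accepting computation forces acceptance. It therefore does not apply to reductions to counting problems, where computations can cancel. Nor does it give a time-space tradeoff for general deterministic algorithms, which must read entire tables. The question of Alekhnovich and Razborov remains open for such algorithms.

\end{document}
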